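\documentclass[10pt]{amsart}
\theoremstyle{plain}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem*{tm}{Theorem}
\newtheorem*{cor}{Corollary}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\kh}{{Kh}}
\newcommand{\Sk}{{\mathcal S}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\co}{\colon}
\newcommand{\Vh}{\widehat V}

\title{Khovanov's invariant for closed surfaces in four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the sharp form, in an arbitrary four-manifold, of the theorem that
Khovanov homology does not see the knotting of a closed surface in \(\R^4\).
In every positive genus the bound is attained by a topologically unknotted
surface in an open subset of \(\R^4\) homeomorphic to \(\R^4\).
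\end{abstract}

\maketitle

\section{Introduction}

The cobordism maps in Khovanov homology attach an integer to every closed
oriented surface in \(\R^4\), called its Khovanov--Jacobsson number. Rasmussen
\cite{Ras} and Tanaka \cite{Tanaka} proved that for a torus this number is
\(2\), however the torus is knotted. Tanaka obtained a corresponding formula in
every genus using Bar-Natan's deformation \cite{BN}, and Gujral and Levine
\cite{GL} treated disconnected surfaces. The skein lasagna modules of Morrison,
Walker and Wedrich \cite{MWW1,MWW2} allow the same question to be asked in any
oriented smooth four-manifold \(X\). Our aim is to determine how much of the
theorem survives there.

We use the Frobenius algebra
\[
A=\Z[H][x]/(x^2-Hx),\qquad \epsilon(1)=0,\quad\epsilon(x)=1,
\]
and write \(\omega=2x-H\) for its handle element, so that \(\omega^2=H^2\). Let
\(\Sk(X)\) be the resulting skein lasagna module. A closed connected oriented
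surface \(\Sigma\subset X\) of genus \(g\), labeled by \(a\in A\), has a class
\([\Sigma,a]\in\Sk(X)\). If \(\Sigma\) is \emph{unknotted}, that is, bounds a
handlebody, this class is \(\epsilon(\omega^ga)[\emptyset]\). We therefore set
\[
\delta_\Sigma\co A\to\Sk(X),\qquad
\delta_\Sigma(a)=[\Sigma,a]-\epsilon(\omega^ga)[\emptyset].
\]
Since \(\Sk(\R^4)=\Z[H]\) and \(\epsilon(\omega)=2\), the theorem of Rasmussen
and Tanaka says that \(\delta_\Sigma=0\) when \(X=\R^4\).

For a null-homologous surface in a general \(X\), it is known that the image of
\(\delta_\Sigma\) is \(H\)-torsion; see \cite{MWW2,RW,Sul}. On the other hand,
OpenAI has announced homotopy four-spheres containing a torus whose parallel
copies give linearly independent classes over \(\Q\) at \(H=0\). (We take the
statement from \cite{AP}; see also the use of Ren's annular supertrace in
\cite{AAPY}. Nothing below depends on these results.) This leaves open how
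large the order of the torsion can be, and whether it is present for surfaces
which are topologically trivial. We answer both questions.

\begin{tm}
Let \(g\geq0\) and \(k\geq1\).
\begin{enumerate}
\item If a closed connected oriented surface \(\Sigma\subset X\) of genus \(g\)
bounds a compact connected oriented three-manifold in \(X\) with a Heegaard
splitting of genus \(g+k\), then \(\omega^kA\subset\ker\delta_\Sigma\).
\item There is such a pair \((X,\Sigma)\) for which
\(\ker\delta_\Sigma=\omega^kA\).
\item If \(g\geq1\), the pair in \textup{(2)} can be chosen so that \(X\) is an
open subset of \(\R^4\), and \((X,\Sigma)\) is homeomorphic to \(\R^4\) with an
unknotted surface. Moreover, for every integer \(m\) there is a homomorphism
from the undeformed \textup{(}\(H=0\)\textup{)} skein lasagna module of \(X\) to
\(\Z\) taking \([\emptyset]\) to \(1\) and \([\Sigma,1]\) to \(m\).
\end{enumerate}
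\end{tm}

Every null-homologous \(\Sigma\) satisfies the hypothesis of (1) for some \(k\).
Since \(\Z[H]\) is torsion free, (1) contains the theorem of Rasmussen and
Tanaka. Its proof is short and is essentially Tanaka's; the substance of the
theorem lies in (2) and (3). By (3), the value \(2\) depends on the smooth
structure of \(\R^4\): in a suitable exotic \(\R^4\), a single topologically
unknotted torus has every integer as a Khovanov--Jacobsson number. For \(g=0\)
our manifolds are not simply connected, and we do not know whether (3) holds for
spheres.

Attaching an oriented tube to a surface has the same effect as multiplying its
label by \(\omega\), so the theorem also computes stabilization numbers.

\begin{cor}
For all \(g,k\geq1\), there is a topologically unknotted smooth surface of genus
\(g\) in an exotic \(\R^4\) which can be smoothly unknotted by attaching \(k\)
tubes, but not by attaching fewer.
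\end{cor}

Baykur and Sunukjian \cite{BS} asked how many stabilizations are needed to undo
exotic knotting. Earlier lower bounds are due to Guth \cite{Guth} and Sullivan
\cite{Sul} for surfaces with boundary, and to Hayden, Kang and Mukherjee
\cite{HKM} and Auckly \cite{Auckly} for closed surfaces. In the corollary the
second surface is the unknot, and the number is determined exactly.

The proof reduces the problem to three dimensions. In
section~\ref{Sec:Twists} we show that the Bar-Natan skein module of a
three-manifold \(Y\) with boundary injects into \(\Sk(Y\times I)\), and that for
suitable \(Y\) it is the whole of one summand of the module of a simply connected
four-manifold. This builds on Rozansky's analysis of full twists \cite{Roz} (see
also \cite{Willis}) and on the computations in \cite{MN,RW}. In
section~\ref{Sec:Small} we use Heegaard splittings of high distance to bound the
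torsion order from below. Freedman's \(h\)-cobordism theorem supplies the
topological statement in section~\ref{Sec:Examples}.

\section{Cobordisms and fillings}

\subsection{Induced maps}
We write \(\kh(L)\) for the link homology defined by \(A\), with Khovanov's
conventions. (The mirror convention of \cite{MWW1} amounts to reversing the
orientation of \(X\).) Framings affect only grading conventions and are
suppressed, and superscripts denote homological degree. Khovanov's cobordism
maps are well defined up to sign, for tangles as well as links \cite{BN}. The
signs can be corrected to give a functor on oriented cobordisms in
\(S^3\times I\) \cite{Blanchet,BHPW,MWW2}. We need three facts about this functor.

\begin{enumerate}
\item[(F1)] On unlinks and unknotted cobordisms it is the TQFT of \(A\). In
particular, discs labeled \(1\) or \(x\) form a basis for the homology of an
unlink.
\item[(F2)] Its groups can be identified with Khovanov's so that the maps of an
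unlabeled cobordism agree up to sign, and the label \(x\) on a strand acts as
Khovanov's \(x\) or as \(H-x\) \cite{BHPW}.
\item[(F3)] An unlabeled oriented surface in \(B^4\) without closed components
gives an element of infinite order in the homology of its boundary. Indeed,
tensoring with \(\Q\) at \(H=2\) gives Lee's theory, where the class is a nonzero
combination of canonical generators \cite[Proposition 3.2]{Ras}.
\end{enumerate}

\subsection{Two-handles}
For a link \(L\subset\partial X\), the module \(\Sk(X;L)\) is spanned by compact
oriented surfaces in the complement of finitely many balls, with outer boundary
\(L\) and with a homology class labeling the link on each ball. The relations are
multilinearity, isotopy, and evaluation of the part of a filling that lies in a
larger ball \cite{MWW1,MWW2}. We have \(\Sk(B^4;L)=\kh(L)\), and
orientation-preserving embeddings of four-manifolds induce maps on \(\Sk\). The
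empty filling is nonzero in Lee's theory over \(\Q\) \cite{MWW2,RW}, so
\begin{equation}\label{Eq:Empty}
2[\emptyset]\neq0\quad\text{in }\Sk(X).
\end{equation}
Let \(\Sk^0(X)_0\) be the direct summand of \(\Sk(X)\) in homological degree zero
and homology class zero.

Suppose that \(X\) is obtained from a \(1\)-handlebody \(X_0\) by attaching
\(2\)-handles along a framed link \(L\). For a tuple \(r=(r_i)\) of nonnegative
integers, let \(L_r\) be the cable with \(2r_i\) alternately oriented copies of
the \(i\)th component. Capping with core discs gives maps
\(q_r\co\Sk^0(X_0;L_r)\to\Sk^0(X)_0\). The \(2\)-handle formula
\cite[Theorem 1.1]{MN}, \cite[Section 3]{MWW3} states that these induce an
isomorphism
\begin{equation}\label{Eq:Handles}
\Bigl(\bigoplus_r\Sk^0(X_0;L_r)\Bigr)\Big/\bigl(b(v)\sim v,\ \
\psi(v,a)\sim\epsilon(a)v\bigr)\ \cong\ \Sk^0(X)_0 .
\end{equation}
Here \(b\) is the cobordism given by a braid on the copies of one component
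which preserves the pattern of orientations, and \(\psi(\cdot,a)\) creates two
adjacent copies by an annulus labeled \(a\). The proof is a general position
argument with respect to the cocores, and it is the same for the deformed and
undeformed theories; see \cite{RW,Sul}.

\subsection{Surfaces in three-manifolds}
We use an oriented version of the Bar-Natan skein module of Asaeda and Frohman
\cite{AF}.

\begin{dfn}
Let \(Y\) be a compact oriented three-manifold and \(P\subset\partial Y\) a
subsurface. The \(\Z[H]\)-module \(\B(Y,P)\) is spanned by isotopy classes of
compact regions \(Q\subset Y\) with \(Q\cap\partial Y=P\), where each component
of the frontier \(F\) of \(Q\) is labeled, multilinearly, by an element of
\(A\). The relations are as follows.
\begin{enumerate}
\item A sphere labeled \(a\) which bounds a ball containing no other part of
\(F\) may be erased at the cost of a factor \(\epsilon(a)\).
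\item \(F\) may be compressed along any disc, provided the labels on the two new
discs are multiplied by \(\Delta(1)=x\otimes1+1\otimes x-H\).
\end{enumerate}
We write \(\B(Y)=\B(Y,\emptyset)\).
\end{dfn}

The boundary of the disc in (2) need not be essential. We orient \(F\) as the
boundary of \(Q\). If \(Y\) is a handlebody then \(F\) and \(P\) determine \(Q\),
and we speak only of \(F\). Both relations take place in a ball, so by (F1) they
hold in skein lasagna modules. Thus an embedding \(Y\subset X\) induces a map
\(\kappa\co\B(Y)\to\Sk^0(X)_0\).

A nonseparating compression multiplies the label by \(\omega\). In the situation
of part (1) of the theorem, the Heegaard surface compresses on one side to
\(\Sigma\), by \(k\) such compressions, and on the other side to a trivial
sphere, by \(g+k\) of them. Its class with label \(a\) is therefore equal both to
\([\Sigma,\omega^ka]\) and to \(\epsilon(\omega^{g+k}a)[\emptyset]\). This proves
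part (1).

\section{Full twists}
\label{Sec:Twists}

Let \(B\subset S^3\) be a ball and let \(\alpha_1,\dots,\alpha_l\) be disjoint
arcs in \(\partial B\). Drill a tunnel in \(B\) beneath each arc to obtain a
handlebody \(N\). Between \(\alpha_j\) and its tunnel there is a disc \(D_j\),
and these discs cut \(N\) into a ball. For \(n\geq1\), let \(e_n\co N\to S^3\) be
the embedding obtained by inserting \(n\) right-handed full twists at each
\(D_j\).

Let \(\beta\subset\partial N\) be a union of disjoint simple closed curves,
isotoped to meet each \(\partial D_j\) only in the interior of \(\alpha_j\). We
call \(\beta\) \emph{planar} if it lies in \(\partial B\). Let \(Y\) be obtained
from \(N\) by attaching three-dimensional \(2\)-handles along \(\beta\). Every
compact connected oriented three-manifold with nonempty boundary arises in this
way. Let \(X_n\) be obtained from \(B^4\) by attaching \(2\)-handles along
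\(e_n(\beta)\), with the framing given by \(e_n(\partial N)\). Regarding
\(e_n(N)\times I\) as part of a collar of \(S^3\), and pushing \(\beta\) slightly
into \(N\), we obtain an embedding \(Y\times I\subset X_n\).

\begin{prop}\label{Prop:Compare}
\textup{(a)} If \(\beta\) is planar, then \(\kappa\co\B(Y)\to\Sk^0(X_n)_0\) is an
isomorphism for every \(n\geq1\). The corresponding summand of the undeformed
module is \(\B(Y)/H\B(Y)\).

\textup{(b)} For arbitrary \(\beta\), the map \(\kappa\co\B(Y)\to\Sk(Y\times I)\)
is injective.
\end{prop}

The proof occupies the rest of this section. The \emph{through-degree} of a
crossingless tangle is the number of its arcs which join top to bottom, and the
tangle is \emph{split} if this number is zero. The first lemma is due to Rozansky
\cite{Roz}. We include a proof because it matters that the bound does not depend
on the number of strands.

\begin{lem}\label{Lem:Twist}
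Let \(T\) consist of \(n\) right-handed full twists on \(2m\) alternately oriented
strands. Its complex is homotopy equivalent to a bounded complex of crossingless
tangles in degrees \(\leq0\), all of whose terms in degrees \(>-2n\) are split.
\end{lem}

\begin{proof}
First use the unshifted grading, in which each crossing contributes degrees \(0\)
and \(1\). We claim that the full twist on \(s\) strands is equivalent to a
complex whose terms of through-degree \(d\) lie in degrees at most
\((s^2-d^2)/2\). This is clear for \(s=1\). The full twist on \(s\) strands is the
full twist on \(s-1\) strands composed with the braid \(J_s\) in which the last
strand circles the others. Compose \(J_s\) with a term of through-degree \(d\) in
the complex for \(s-1\) strands. Its \((s-1-d)/2\) caps can be pulled through
\(J_s\) by two Reidemeister II moves each. This replaces \(J_s\) by \(J_{d+1}\)
and shifts the degree by \(s-1-d\). The complex of \(J_{d+1}\) has the identity
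in degree \(0\); its other terms have through-degree at most \(d-1\) and degree
at most \(2d\). The claim follows, because
\[
\frac{(s-1)^2-d^2}{2}+(s-1-d)=\frac{s^2-(d+1)^2}{2}
=\frac{s^2-(d-1)^2}{2}-2d .
\]
For \(s=2m\) and the alternating orientation there are \(s^2/2\) negative
crossings. After shifting, all terms lie in degrees \(\leq0\), and those which
are not split lie in degrees \(\leq-2\). Now take the \(n\)-fold composite, and
note that a composite with a split factor is split.
\end{proof}

Let \(P_r\subset\partial N\) consist of \(r_i\) thin annuli parallel to the
\(i\)th component of \(\beta\). Then \(L_r=e_n(\partial P_r)\) is the cable which
appears in \eqref{Eq:Handles} for \(X_n\). Pushing surfaces from \(e_n(N)\) into
\(B^4\) gives a map
\[
\iota\co\B(N,P_r)\to\kh^0(L_r).
\]
The link \(L_r\) has a diagram with a box \(T_j\) at each \(\alpha_j\),
containing \(n\) full twists on \(2m_j\) alternately oriented strands. Let \(c\)
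be the part of the diagram outside the boxes, and let \(p\) be the number of its
positive crossings. These come from strands which run through the tunnels. Thus
\(p\) is independent of \(n\), and if \(\beta\) is planar then \(c\) has no
crossings at all.

\begin{lem}\label{Lem:Top}
If \(2n\geq p+2\), then \(\iota\) is an isomorphism.
\end{lem}

\begin{proof}
We first find a presentation of \(\kh^0(L_r)\), using Khovanov's maps without
sign corrections. Let \(\Lambda_m=\bigoplus_{a,b}\kh(\bar ab)\) be the arc ring
\cite{Kh}, where \(a\) and \(b\) range over crossingless matchings of \(2m\)
points. For a tangle \(T\), let \(K(T)\) be the associated complex of bimodules,
the direct sum of the complexes of the links \(\bar aTb\). Write
\(c(z_1,\dots,z_l)\) for the result of placing tangles \(z_j\) in the boxes. Then
\[
M=\bigoplus_{a_j,b_j}\kh\bigl(c(a_1\bar b_1,\dots,a_l\bar b_l)\bigr)
\]
is a module over
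\(\Lambda=\bigotimes_j(\Lambda_{m_j}\otimes\Lambda_{m_j}^{\rm op})\). Each link
in this sum lies on the boundary of the ball obtained by cutting \(e_n(N)\) along
the discs \(D_j\). It is therefore an unlink, with homology in degree zero. For
crossingless \(z_j\), the saddles which contract matchings with their mirror
images give a map
\[
M\otimes_\Lambda\textstyle\bigotimes_jK(z_j)\to\kh^0(c(z_1,\dots,z_l)).
\]
It is natural for cobordisms of the \(z_j\). It is an isomorphism when they are
all split, since \(K(a\bar b)\) is the projective bimodule generated by the
idempotent of the pair \((a,b)\).

Replace each \(T_j\) by the complex of Lemma~\ref{Lem:Twist}, and pass to its
subcomplex in degrees \(>-2n\). The discarded terms have total degree at most
\(p-2n\leq-2\), so the zeroth homology is unchanged. Every remaining tuple of
terms is split, and its union with \(c\) has homology only in degree zero. Hence
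\(\kh^0(L_r)\) is the cokernel of the map from the homology of the tuples of
degree \(-1\) to that of the tuples of degree \(0\). By right exactness of the
tensor product, contraction induces an isomorphism
\[
M\otimes_\Lambda\textstyle\bigotimes_jH^0K(T_j)\cong\kh^0(L_r).
\]

The tangle \(T_jb\) is isotopic to \(b\). So \(H^0K(T_j)\) is free of rank one as
a left module, on \(u=\sum_bu_b\), where \(u_b\) is the class of the discs
bounded by the unlink \(\bar bT_jb\). Apart from idempotents, \(\Lambda_{m_j}\) is
generated by dots and by the elements \(1\otimes\dots\otimes1\in\kh(\bar ab)\),
which act by unlabeled cobordisms. Such a cobordism \(f\) can be slid through the
twists, so \(uf=\pm fu\). Moving a dot across a crossing replaces \(x\) by \(H-x\)
up to homotopy, and each strand meets an even number of crossings, so \(uf=fu\)
when \(f\) is a dot. It follows that \(\kh^0(L_r)\) is the quotient of
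\[
M_0=\bigoplus_{a_j}\kh\bigl(c(a_1\bar a_1,\dots,a_l\bar a_l)\bigr)
\]
by relations of the following form: applying a generator \(f\) on one side of a
box is equal, up to the sign just found, to applying it on the other side.

We now return to the corrected signs. The skein module of a ball is spanned by
labeled discs, so by (F1) each summand of \(M\) is the skein module of the
cut-open handlebody with the appropriate boundary curves. Regluing gives a map
\(\gamma\co M_0\to\B(N,P_r)\). It is onto, because circles of intersection with
the \(D_j\) can be removed by compression. Up to a sign on each summand, the
quotient map \(M_0\to\kh^0(L_r)\) is \(\iota\gamma\): both attach the bands
\(a_j\times I\) running through the twisted handles. Thus \(\iota\) is onto.

By (F2), \(\ker\iota\gamma\) is spanned by elements \(f_+(v)-f'_-(v)\), where
\(v\) lies in a summand of \(M\) and the subscripts indicate the two sides of
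some \(D_j\). Here \(f'=\pm f\) if \(f\) is an unlabeled cobordism, while
\(f'\) is \(x\) or \(H-x\) if \(f=x\) is a dot. The choice depends only on \(f\)
and the summand. In any case \(f_+(v)-f_-(v)\) lies in \(\ker\gamma\), since it
is a difference of isotopic surfaces. Suppose that \(f'\neq f\), and take \(v\) to
be the union of unlabeled discs. Subtracting the two relations shows that either
\(2[F]=0\) or \([F,\omega]=0\) in \(\kh^0(L_r)\), for an unlabeled surface \(F\)
without closed components. As \([F,\omega]\) is the class of \(F\) with a handle
added, both contradict (F3). Hence \(f'=f\) throughout,
\(\ker\iota\gamma=\ker\gamma\), and \(\iota\) is injective.
\end{proof}

To handle the braid relations in \eqref{Eq:Handles}, we need the following
observation of Grigsby, Licata and Wehrli \cite{GLW}, whose proof applies to the
deformed theory.

\begin{lem}\label{Lem:Braid}
Let \(\sigma\) be the cobordism which exchanges two adjacent strands of a cable by
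a half twist of either sign. Let \(E\) be the cobordism which caps these strands
off by an annulus and then recreates them by another. On the homology of the
unoriented, unshifted complex, \(\sigma=\pm1\pm E\).
\end{lem}

\begin{proof}
A movie for \(\sigma\) creates two crossings by a Reidemeister II move, carries
one of them around the cable by Reidemeister III moves, and cancels the pair.
View each complex as a cone on the traveling crossing. The Reidemeister III maps
may be taken to be triangular with respect to this cone, with diagonal entries
given up to sign by the isotopies of the two resolved diagrams
\cite[Section 4.3]{BN}. The two Reidemeister II maps involve only the resolution
in which both crossings are smoothed along the cable and the one in which both
are smoothed across it. An off-diagonal entry changes the traveling crossing from
its \(0\)- to its \(1\)-resolution and leaves the fixed crossing alone, so its
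contribution is killed by the last map. The first of the two remaining terms is
\(\pm1\). In the second, a small circle is born and stretched along the cable,
while the long circle shrinks and dies. This cobordism is \(E\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Compare}]
Suppose Lemma~\ref{Lem:Top} applies to \(r\), and hence to all smaller tuples.
Define \(\pi_r\co\kh^0(L_r)\to\B(Y)\) by applying \(\iota^{-1}\) and capping with
discs parallel to the cores of the \(2\)-handles of \(Y\). Then
\(\kappa\pi_r=q_r\) as maps to \(\Sk(X_n)\). We claim that these maps respect the
relations in \eqref{Eq:Handles}.

Creating two adjacent strands by an annulus labeled \(a\), and then capping, adds
a trivial sphere labeled \(a\). Thus \(\pi\psi(v,a)=\epsilon(a)\pi(v)\). In
particular, \(\pi_r\) vanishes on the image of the creation of an unlabeled
annulus, in any position. Write a braid \(b\) as a product of half twists and
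expand by Lemma~\ref{Lem:Braid}. Every term but one ends with such a creation, so
\(\pi_rb=\pm\pi_r\). If the sign were negative, then
\(q_r=q_rb=\kappa\pi_rb=-q_r\). But the image of \(q_r\) contains
\([\emptyset]\), represented by thin annuli labeled \(x\), so this would
contradict \eqref{Eq:Empty}. The claim follows.

If \(\beta\) is planar, Lemma~\ref{Lem:Top} applies to all \(r\), and we obtain
\(\pi\co\Sk^0(X_n)_0\to\B(Y)\) with \(\kappa\pi=1\). Any region in \(Y\) can be
isotoped to meet the \(2\)-handles in slabs parallel to their cores, so
\(\pi\kappa=1\) as well. In this case the complex of \(L_r\) is equivalent to a
complex of free modules in degrees \(\leq0\), and its zeroth homology commutes
with setting \(H=0\). Together with \eqref{Eq:Handles}, this proves (a).

For (b), suppose \(\kappa(y)=0\) in \(\Sk(Y\times I)\), and lift \(y\) to
\(\bigoplus_r\B(N,P_r)\). By \eqref{Eq:Handles} with \(X_0=N\times I\), the image
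of this lift in \(\bigoplus_r\Sk^0(N\times I;\partial P_r)\) is a finite sum of
relations. Only finitely many \(r\) occur, so we may choose \(n\) large enough for
Lemma~\ref{Lem:Top} to apply to all of them. The embedding
\(e_n(N)\times I\subset B^4\) carries these relations to relations among the
groups \(\kh^0(L_r)\). Applying the maps \(\pi_r\) gives \(y=0\).
\end{proof}

\section{Surfaces of small genus}
\label{Sec:Small}

Put \(G=g+k\). Let \(V\) be a compact connected oriented three-manifold with
connected boundary of genus \(g\). Let \(\Vh=V\) if \(g\geq1\), and let \(\Vh\) be
\(V\) capped off by a ball if \(g=0\). We consider the condition
\begin{itemize}
\item[\((*)\)] \(\Vh\) is irreducible, has incompressible or empty boundary, and
has Heegaard genus \(G\). Every closed connected orientable incompressible surface
in \(\Vh\) of genus \(h\), with \(1\leq h<G\), is parallel to the boundary.
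\end{itemize}

\begin{lem}\label{Lem:Exists}
There is a \(V\) satisfying \((*)\). If \(g\geq1\), it may be taken to be the
exterior of a genus \(g\) handlebody in \(S^3\).
\end{lem}

\begin{proof}
If \(G=1\), take \(\Vh=\R P^3\). Otherwise it suffices to find a genus \(G\)
Heegaard splitting of distance \(d>2G\). Such a manifold is irreducible with
incompressible boundary \cite{CG}; a closed essential surface of genus \(h\) in
it satisfies \(d\leq2h\) \cite{Hartshorn,Sch}; and any splitting of genus less
than \(d/2\) is a stabilization or boundary stabilization of the given one
\cite{ST}.

For \(g=0\), splittings of arbitrarily high distance were constructed by Hempel
\cite{Hempel}. For \(g\geq1\), Minsky, Moriah and Schleimer \cite{MMS} give a knot
in \(S^3\) whose exterior has a genus \(G\) splitting of distance greater than
\(2G\). Its compression body has \(G-1\) one-handles. Drill out the cores of
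\(g-1\) of them, extended to the boundary torus. The result is the exterior of a
genus \(g\) handlebody, with the same Heegaard surface. Every compressing disc of
the new compression body is one of the old, so the distance has not decreased.
\end{proof}

\begin{prop}\label{Prop:Functional}
Suppose \(V\) satisfies \((*)\), and let \(\Sigma\) be the frontier of the
complement of a collar of \(\partial V\). There is a homomorphism
\(\lambda\co\B(V)\to A/\omega^kA\) with \(\lambda(\emptyset)=0\) and
\(\lambda(\Sigma,a)=a\).
\end{prop}

The idea is that a surface of genus less than \(G\) has a preferred inside. A
sphere in \(\Vh\) bounds a unique ball, and a boundary-parallel surface cuts off a
collar. We call this ball or collar its \emph{small side}. We identify an integral
\(3\)-chain with boundary \(F\) with a locally constant function on \(\Vh-F\) that
jumps by one across \(F\). Two such functions differ by a constant.

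\begin{lem}\label{Lem:Inside}
To each closed connected oriented surface \(F\subset\Vh\) of genus less than \(G\)
one can assign such a function \(u_F\), with the following properties. Here \(u\)
is extended additively to disconnected surfaces.
\begin{enumerate}
\item The assignment is natural under ambient isotopy, and \(u_{-F}=-u_F\).
\item If \(F\) is a sphere or is boundary-parallel, and is oriented as the
boundary of its small side \(U\), then \(u_F\) is the indicator function \(1_U\).
\item If \(F\) lies in a ball, then \(u_F\) vanishes outside that ball.
\item If \(F_D\) is obtained by compressing \(F\) along a disc \(D\), then
\(u_F=u_{F_D}\) away from \(D\).
\end{enumerate}
\end{lem}

\begin{proof}
We induct on the genus \(h\) of \(F\). If \(F\) is a sphere or is incompressible,
(2) is the definition. Otherwise choose a compressing disc \(D\) with essential
boundary. The components of \(F_D\) have smaller genus, so we may define \(u_F\)
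by (4). In particular \(F\) separates. We must show that \(u_F\) is independent of
\(D\).

If two such discs \(D\) and \(D'\) are disjoint, then \(F_D\) and \(F_{D'}\) have a
common compression, and the two definitions agree by induction. Any two essential
discs on the same side of \(F\) are joined by a sequence of essential discs in
which consecutive ones are disjoint; this follows from the usual innermost circle
and outermost arc surgeries. It remains to compare the two sides when \(F\)
compresses on both, and every essential disc on one side meets every essential
disc on the other.

Compress \(F\) as far as possible on each side, obtaining surfaces \(F_+\) and
\(F_-\). They cobound a connected region \(Z\) containing \(F\). When its
boundary spheres are filled in, \(Z\) has \(F\) as a strongly irreducible Heegaard
surface, so \(\partial Z\) is incompressible in \(Z\) \cite{CG}. By maximality it
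is also incompressible on the outside, and hence in \(\Vh\). By \((*)\), each
component of \(\partial Z\) is a sphere or is boundary-parallel.

If all their small sides lay outside \(Z\), then \(F\) would be a Heegaard surface
for \(\Vh\), contrary to \(h<G\). So \(Z\) lies in the small side \(U_0\) of one
component. The small sides \(U_i\) of the other components are then contained in
the ball or collar \(U_0\), and \(Z\) is what remains when they are removed. With
the boundary orientation we get
\[
u_{\partial Z}=1_{U_0}-\textstyle\sum_{i}1_{U_i}=1_Z .
\]
Thus \(u_{F_+}=u_{F_-}\) outside \(Z\), and the two sides give the same \(u_F\).

Property (1) is now clear. Property (3) is clear for spheres, and otherwise follows
by induction, because a surface of positive genus in a ball compresses within that
ball. Finally we check (4) when \(\partial D\) is inessential. Then \(F_D\) consists
of a surface \(F'\) of genus \(h\) and a sphere, which bounds a ball. If this ball
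contains \(F'\), then \(F\cup D\) lies in a ball and we use (3). If not, \(F\) is
isotopic to \(F'\) across the ball, and we use (1) and (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Functional}]
For a connected \(F\subset V\) of genus \(h<G\), let \(\nu(F)\) be the value of
\(-u_F\) on \(\partial V\). This integer is invariant under isotopy in \(V\) and
additive under compression in \(V\). It is \(1\) for \(\Sigma\), and \(0\) for a
sphere bounding a ball in \(V\). It also vanishes if \(h<g\), since \(F\) then
compresses to such spheres. For a connected surface of any genus \(h\), put
\[
\mathrm{ev}(F,a)=\epsilon(\omega^ha),\qquad
\ell(F,a)=\begin{cases}\nu(F)\,\omega^{h-g}a&\text{if }g\leq h<G,\\
0&\text{otherwise.}\end{cases}
\]
For a surface with labeled components \((F_i,a_i)\), define
\[
\lambda=\sum_i\ell(F_i,a_i)\prod_{j\neq i}\mathrm{ev}(F_j,a_j)\ \in\ A/\omega^kA .
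\]
The product of the values of \(\mathrm{ev}\) satisfies both skein relations, and
\(\ell\) vanishes on trivial spheres. So we need only compare \(\ell(F,a)\) with the
terms of \(\lambda\) produced by compressing \(F\).

A nonseparating compression gives \((F',\omega a)\), with \(F'\) of genus \(h-1\).
If \(h<G\), then \(\nu(F')=\nu(F)\) and the two values of \(\ell\) agree. If
\(h\geq G\), both vanish modulo \(\omega^k\).

A separating compression gives \(F'\sqcup F''\), of genera \(h'+h''=h\), labeled
by \(\Delta(a)=\sum a'\otimes a''\). Since
\(\sum a'\epsilon(\omega^{h''}a'')=\omega^{h''}a\), the term in which \(\ell\) is
applied to \(F'\) equals \(\nu(F')\omega^{h-g}a\) when \(g\leq h'<G\), and zero
otherwise. The same holds for \(F''\). If \(h<G\), these terms add up to
\(\ell(F,a)\) by the additivity of \(\nu\). If \(h\geq G\), everything vanishes
modulo \(\omega^k\). Thus \(\lambda\) is well defined, and it has the stated values.
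\end{proof}

\section{Contractible manifolds}
\label{Sec:Examples}

Suppose that \(g\geq1\), and that \(V\) is the exterior in \(S^3\) of a bouquet
\(\Gamma\) of \(g\) circles. Let \(\mu_1,\dots,\mu_g\subset\partial V\) be
meridians of these circles. Attaching three-dimensional \(2\)-handles to \(V\)
along the \(\mu_i\) gives \(B^3\). Let \(W\) be obtained from \(V\times I\) by
attaching \(2\)-handles along the curves \(\mu_i\times\{1/2\}\), with framing two
more than that given by \(\partial V\). Then \(W\) is homotopy equivalent to
\(B^3\), hence contractible. (For \(g=1\), these are manifolds of the kind used by
Gompf \cite{Gompf} to construct corks.) Let \(V_0\subset\operatorname{int}W\) be a
level copy of \(V\) with a collar removed, and put \(\Sigma=\partial V_0\).

\begin{lem}\label{Lem:Embed}
There is a planar curve system whose three-manifold \(Y\) is diffeomorphic to \(V\),
together with an embedding \(W\subset X_2\) which takes \(V_0\) to the complement of
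a collar in \(Y\).
\end{lem}

\begin{proof}
Put \(\Gamma\) in bridge position with respect to \(\partial B\). Thus
\(\Gamma\cap B\) consists of trivial arcs, at least one on each circle, and the rest
of \(\Gamma\) consists of trees which can be pushed disjointly into \(\partial B\).
Use the arcs as tunnels to define \(N\). Let \(\beta\) consist of curves in
\(\partial B\) surrounding all but one of the trees. Then \(V\) is \(N\) with
\(2\)-handles attached along \(\beta\). The \(\mu_i\) may be drawn as small circles
around ends of tunnels, disjoint from \(\beta\).

For each \(i\), add a short arc which crosses \(\mu_i\) once and meets nothing else,
drill the corresponding tunnel, and add \(\mu_i\) to the curve system. The system is
still planar. The disc over the new tunnel meets \(\mu_i\) once and misses the other
curves, so we have added a canceling pair of handles within a collar of
\(\partial V\). Hence the new three-manifold \(Y\) is \(V_0\) with a collar attached.
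Under \(e_2\), the new twists leave the link \(e_2(\beta\cup\mu)\) unchanged and
increase the framing of each \(\mu_i\) by two. So \(X_2\) contains \(V\times I\)
together with the handles defining \(W\).
\end{proof}

\begin{lem}\label{Lem:Top4}
The manifold \(W\) embeds smoothly in \(S^4\). There is an open set
\(X\subset\operatorname{int}W\) containing \(V_0\) such that \((X,\Sigma)\) is
homeomorphic to \(\R^4\) with an unknotted surface.
\end{lem}

\begin{proof}
The framing of a five-dimensional \(2\)-handle is determined by its parity. Hence
\(W\times I\) is unchanged if we replace our framings by those given by
\(\partial V\), and it becomes \(B^3\times I\times I\). The diffeomorphism is the
identity near \(V_0\). Thus the double \(W\cup-W=\partial(W\times I)\) is \(S^4\),
and \(V_0\) lies in an equatorial \(S^3\) as the exterior of \(\Gamma\). In
particular \(\Sigma\) is unknotted in this \(S^4\).

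Let \(W'\) be the exterior of \(V_0\) in \(W\). We may regard \(V_0\) as
\(V\times\{1\}\subset\partial W\) pushed into a collar. Then \(W'\) is homotopy
equivalent to the union of \(W\) and a copy of \(\partial W\), glued along the
complement of \(V\times\{1\}\). By van Kampen's theorem, \(\pi_1(W')\) is the
quotient of \(\pi_1(V)\) by the normal closure of \(\pi_1(\partial V)\). This is
trivial, as the \(\mu_i\) normally generate \(\pi_1(V)\).

Remove a tubular neighborhood of \(\{\mathrm{pt}\}\times I\) from \(W\times I\). The
result \(C\) is a cobordism, relative to the boundary, from \(\partial W\times I\) to
\(W\#-W\). It is simply connected, and \(H_*(C,\partial W\times I)=0\). Glue \(C\) to
\(W'\times I\) along a collar of \(\partial W\) in \(W'\times\{1\}\). We obtain a
simply connected \(h\)-cobordism, relative to the boundary, from \(W'\) to
\((W'\cup_{\partial W}-W)\#W\). By Freedman's theorem \cite[Theorem 7.1A]{FQ} it is a
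topological product. Restoring the neighborhood of \(V_0\), we find a homeomorphism
\[
(W,V_0)\cong(S^4,V_0)\#W .
\]
The ball used for the connected sum can be moved off the equator without meeting
\(V_0\). Let \(X\) correspond to its complement in \(S^4\).
\end{proof}

We can now complete the proof of the theorem. Choose \(V\) by Lemma~\ref{Lem:Exists}.
By Proposition~\ref{Prop:Functional}, the element
\[
(\Sigma,a)-\epsilon(\omega^ga)\,\emptyset\ \in\ \B(V)
\]
is mapped by \(\lambda\) to \(a\), so it is nonzero unless \(a\in\omega^kA\). By
Proposition~\ref{Prop:Compare}(b) it remains nonzero in \(\Sk(V\times I)\). As
\(\Sigma\) bounds a copy of \(V\), part (1) gives \(\ker\delta_\Sigma=\omega^kA\) for
\(X=V\times I\). This proves (2).

If \(g\geq1\), Lemmas~\ref{Lem:Embed} and~\ref{Lem:Top4} give
\(V_0\subset X\subset W\subset X_2\), where \(X\) is a proper open subset of \(S^4\)
and has the required homeomorphism type. By Proposition~\ref{Prop:Compare}(a), the
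same elements of \(\B(V)\) are nonzero in \(\Sk(X_2)\), and hence in \(\Sk(X)\). Since
\(V_0\subset X\), part (1) again gives \(\ker\delta_\Sigma=\omega^kA\).

Now set \(H=0\). The undeformed module of \(X\) maps to that of \(X_2\), which
projects onto \(\B(V)/H\B(V)\). On the latter we have two integer-valued
homomorphisms: the product \(\mathrm{ev}\) of the evaluations of the components, and
the reduction \(\lambda_0\) of \(\lambda\) modulo \((x,H)\). The first takes
\(\emptyset\) to \(1\). The second takes \(\emptyset\) to \(0\) and \(\Sigma\) to \(1\).
So \(\mathrm{ev}+(m-\mathrm{ev}(\Sigma))\lambda_0\) has the values required in (3).

For the corollary, note that \(X\) is not diffeomorphic to \(\R^4\), because
\(\delta_\Sigma\neq0\). Attaching \(k\) tubes turns \(\Sigma\) into a Heegaard surface
of \(V_0\), which bounds a handlebody. If attaching \(j\) tubes unknots \(\Sigma\), then
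\(\delta_\Sigma(\omega^j)=0\). Hence \(\omega^j\in\omega^kA\), which forces \(j\geq k\).
\qed

\end{document}
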